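\documentclass[12pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bH}{\mathbf H}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\ob}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title[Spin hydrodynamics of the Haldane--Shastry chain]{Spin hydrodynamics of the Haldane--Shastry chain through Cherednik operators}
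\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the hydrodynamic limit, in the Euler scaling, for the magnetization of the quantum Haldane--Shastry chain started from an arbitrary slowly varying product state, pure or mixed. The limit holds at fixed spin and for all times. It is governed by a matrix kinetic equation whose initial condition is a Wiener--Hopf factor. The proof studies one Cherednik operator by means of Hecke relations, following an idea of Cuenca and Do{\l}\k{e}ga. When the axis of magnetization is fixed we obtain free streaming, as predicted by generalized hydrodynamics. For pure states of finite energy we obtain the half-wave maps equation, with no large-spin limit. For partially polarized spin helices we find an explicit damping law that differs from both.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

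\subsection{Overview}
A basic problem of statistical mechanics is to derive macroscopic transport equations from the Schr\"odinger equation of an interacting system. For integrable systems the expected answer is generalized hydrodynamics~\cite{BCDF,CDY}. It has been proved for some classical models, such as hard rods~\cite{BDS} and, in a range of densities, the Toda lattice~\cite{AN}. For interacting quantum spin chains it rests mostly on Bethe ansatz heuristics and on numerics.

The inverse-square chain of Haldane~\cite{Hal} and Shastry~\cite{Sha} is a natural test, because two quite different macroscopic laws have been proposed for it. The first is a kinetic theory of freely streaming quasiparticles~\cite{Bul}. The second is the half-wave maps equation, a nonlinear dispersive equation obtained formally by treating the spins as classical vectors~\cite{ZS,LS}. To our knowledge, neither has been derived rigorously from the quantum dynamics. In this paper we derive both for the magnetization, as special cases of a single limit theorem.

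\subsection{Main results}
Let $\T=\R/2\pi\Z$, with the measure $dx$ normalized to have mass one. Let $\T_N\subset\T$ be the subgroup with $N$ elements, and write $\zeta_x=e^{ix}$. Fix $n\ge2$; the case $n=2$ is spin $\frac12$. On $\cH_N=\bigotimes_{x\in\T_N}\C^n$, let $E^x_{ab}$ be the matrix units at the site $x$. For $x\neq y$, the operator $P_{xy}=\sum_{a,b}E^x_{ab}E^y_{ba}$ exchanges two spins. The Haldane--Shastry Hamiltonian is
\begin{equation}\label{eq:H}
H_N=\frac1N\sum_{x\neq y}\frac{1-P_{xy}}{|\zeta_x-\zeta_y|^2},
\end{equation}
where the sum is over ordered pairs. The coupling at lattice distance $r$ is about $N/(2\pi^2r^2)$, so the Euler scaling of time is built into~\eqref{eq:H}. The antiferromagnet $-H_N$ is obtained by reversing time.

A state $\omega_N$ evolves to $\omega_N^t(O)=\omega_N(e^{itH_N}Oe^{-itH_N})$. We say that operators $O_N$ \emph{converge to $c\in\C$ under $\omega_N$} if $\omega_N\big((O_N-c)^*(O_N-c)\big)\to0$. For self-adjoint $O_N$ this implies that the measured value converges in probability.

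Let $\cD$ be the set of $n\times n$ density matrices. A \emph{profile} is a measurable map $\T\to\cD$. A product state $\omega_N$ is determined by the matrices $\varrho^N_x=(\omega_N(E^x_{ab}))_{a,b}\in\cD$, the transposes of its one-site density matrices. We say that a sequence of product states \emph{has profile $\varrho_0$} if the step functions with values $\varrho_x^N$ converge to $\varrho_0$ in $L^1(\T)$. No continuity is assumed.

We split the main result, Theorem~\ref{thm:main}, into two statements. The first is a law of large numbers.

\begin{theorem}\label{thm:intro1}
Let $\omega_N$ be product states with profile $\varrho_0$. For every $t\in\R$ there is a profile $\varrho(t,\cdot)$, depending only on $\varrho_0$ and $t$, such that for every continuous $\varphi$ and all $a,b$,
\[
\frac1N\sum_{x\in\T_N}\varphi(x)E^x_{ab}\quad\text{converges to}\quad\int_\T\varphi(x)\varrho_{ab}(t,x)\,dx\quad\text{under }\omega_N^t .
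\]
\end{theorem}

The second identifies the limit. Let $\Pi$ be the projection onto the Fourier modes $e^{ikx}$ with $k\ge0$. For a large complex parameter $v$, put
\begin{equation}\label{eq:T0}
\ell(v)=\int_{-1}^1\frac{d\lambda}{v-\lambda}=\log\frac{v+1}{v-1},\qquad T_0(x;v)=\exp\big(\ell(v)\varrho_0(x)\big).
\end{equation}
There is a unique matrix function $A_0(\cdot\,;v)\in\Pi L^2$ such that
\begin{equation}\label{eq:WH}
\Pi\big(T_0^{-1}A_0\big)=1,
\end{equation}
namely $A_0=\sum_{j\ge0}\big(\Pi\circ(1-T_0^{-1})\big)^j1$. It is the analytic Wiener--Hopf factor of $T_0$.

\begin{theorem}\label{thm:intro2}
The Cauchy problem
\begin{equation}\label{eq:A}
\partial_tA+v\,\partial_xA=2(\partial_x\varrho_+)A,\qquad A=1+\frac{2\varrho_+(t,x)}{v}+O(v^{-2}),
\end{equation}
with $A|_{t=0}=A_0$ has a unique solution in the sense of Definition~\ref{def:sol}. The profile in Theorem~\ref{thm:intro1} is determined by $\Pi\varrho=\varrho_+$.
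\end{theorem}

Equation~\eqref{eq:A} is triangular in the Fourier modes, so it makes sense for rough data and for all times. For smooth solutions it follows from the more symmetric equation
\begin{equation}\label{eq:T}
\partial_tT+v\,\partial_xT=\{\partial_x\varrho,T\}+i\big[\,|D|\varrho,T\big],\qquad T=1+\frac{2\varrho}{v}+O(v^{-2}),
\end{equation}
with $T|_{t=0}=T_0$; see Proposition~\ref{prop:local}. Here $\{\cdot,\cdot\}$ is the anticommutator and $|D|$ is the Fourier multiplier $|k|$. Theorem~\ref{thm:main} also shows that~\eqref{eq:A} holds for \emph{every} sequence of initial states, entangled or not, that satisfies a law of large numbers at time zero.

\subsection{Applications}
\subsubsection{Free streaming}
If the matrices $\varrho_0(x)$ commute with one another, then
\begin{equation}\label{eq:free}
\varrho(t,x)=\frac12\int_{-1}^1\varrho_0(x-\lambda t)\,d\lambda
\end{equation}
(Theorem~\ref{thm:free}). In particular, a domain wall melts into a linear profile.

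\subsubsection{Half-wave maps}
Suppose that $\varrho_0\in H^{1/2}$ takes values in rank-one projections. Then so does $\varrho(t)$ at every time, and $Q=\varrho$ is a weak solution of
\begin{equation}\label{eq:HWM}
\partial_tQ=i\big[\,|D|Q,Q\big]
\end{equation}
(Theorem~\ref{thm:HWM}). It agrees with the smooth solution as long as the latter exists. For $n=2$ and $Q=\frac12(1+\mathbf S\cdot\boldsymbol\sigma)$, this is the half-wave maps equation $\partial_t\mathbf S=\mathbf S\times|D|\mathbf S$.

\subsubsection{Spin helices}
A fully polarized helix precesses forever. A helix with any polarization $m<1$ decays, and Theorem~\ref{thm:helix} gives its amplitude explicitly.

\subsection{Previous related works}
The Lax pair of the quantum chain, its description through Dunkl operators and its Yangian symmetry go back to~\cite{SS,Pol,BGHP}. The algebra in Section~\ref{sec:alg} belongs to that theory, and we claim no novelty for it. Kinetic equations for Calogero-type models were obtained on physical grounds in~\cite{BKMC}, and for the Haldane--Shastry chain in~\cite{Bul}. Bulchandani and Essler~\cite{BE} recently found an exact transport equation for the quantum Calogero model.

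The closest rigorous result known to us is that of Lenzmann and Sok~\cite{LSok}, who derived the half-wave maps equation from the \emph{classical} spin chain. Classical dynamics has been derived from quantum spin systems when the spin tends to infinity~\cite{FKL}. Here the spin is fixed, and the couplings between neighbouring sites are as large as the sum of all the others. The half-wave maps equation has been studied through a Lax pair and an explicit formula by G\'erard and Lenzmann~\cite{GL1,GL2}. What is new in our application is the convergence of the quantum chain, not the solvability of that equation. We have not seen \eqref{eq:A} or \eqref{eq:T} in the literature.

\subsection{Methodology}
Cuenca and Do{\l}\k{e}ga~\cite{CD} proved a law of large numbers for discrete particle systems in the regime where the Jack parameter $\theta$ is of order $1/N$. Their key idea is that Hecke relations reduce general expressions in the Cherednik operators to a few special ones, built from the first operator alone.

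We carry this idea to unitary dynamics. The Cherednik operators attached to the chain, once divided by $N/2$, satisfy the Hecke relations with $\theta=2/N$. So the Euler scaling is a regime of the same kind. We use the idea twice. First, the relation between the first Cherednik operator $L$ and the position $Z$ of a tagged spin reduces every word in $Z^{-1}$ and $L$ to products of special words. This closes the equations of motion. Second, an exact version of the recursion in~\cite{CD} computes the spectral data of $L$ in a homogeneous state.

To pass from homogeneous to slowly varying states, we split $L$ into a short-range part and a Hilbert transform. This step is suggested by the singular integral models of Carey and Pincus~\cite{CP}. The exact formula~\eqref{eq:exact} for the evolution is of the same type as the projection method of Olshanetsky and Perelomov~\cite{OP} and the explicit formulas of~\cite{Ger,GL2}.

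\section{Cherednik operators and the tagged spin}\label{sec:alg}

\subsection{Cherednik operators}
Let $\cR=\C[z_1,\dots,z_N]$, let $s_{ij}$ exchange $z_i$ and $z_j$, and write $s_i=s_{i,i+1}$. The Cherednik operators are $\xi_i=z_i\partial_i+\theta(d_i-\frac{N-1}2)$, where
\[
d_i=\frac{N+1}2-i+\sum_{j<i}\frac{z_i}{z_i-z_j}(1-s_{ij})+\sum_{j>i}\frac{z_j}{z_i-z_j}(1-s_{ij}).
\]
The next statement is the coefficient of the top power of $\theta$ in the standard properties of the $\xi_i$; see~\cite[\S2]{Opd}, \cite[\S3]{KS}.

\begin{theorem}\label{thm:cher}
The operators $d_i$ preserve $\cR$ and its grading, commute pairwise, and satisfy the Hecke relations
\begin{equation}\label{eq:hecke}
d_is_i-s_id_{i+1}=1,\qquad d_{i+1}s_i-s_id_i=-1,\qquad d_is_j=s_jd_i\quad(j\ne i-1,i).
\end{equation}
The monomials of each degree can be totally ordered so that, for all $i$,
\[
d_iz^\eta=\Big(\frac{N-1}2-k_i(\eta)\Big)z^\eta+\text{lower monomials},
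\]
where $k_i(\eta)=\#\{j<i:\eta_j\ge\eta_i\}+\#\{j>i:\eta_j>\eta_i\}$.
\end{theorem}

By \eqref{eq:hecke}, symmetric functions of $d_i,d_{i+1}$ commute with $s_i$. The eigenvalues of $d_i$ are among the numbers $\lambda_j=j-\frac{N+1}2$, $1\le j\le N$.

\subsection{Restriction to roots of unity}
Let $\cX$ be the set of the $N!$ orderings $(z_1,\dots,z_N)$ of the $N$-th roots of unity. The $d_i$ commute with multiplication by symmetric polynomials, so they act on $\ell^2(\cX)$. Since $\sum_{j>1}z_j/(z_1-z_j)=-\frac{N-1}2$ on $\cX$, we have there
\[
d_1=\sum_{j>1}c_{1j}s_{1j},\qquad c_{ij}:=\frac{z_j}{z_j-z_i}.
\]
This operator is self-adjoint. Put $h_{ij}=|z_i-z_j|^{-2}=-z_iz_j/(z_i-z_j)^2$ and
\[
Z=z_1,\qquad L=\frac2N\,d_1,\qquad J=\frac1N\Big(1+\sum_{j>1}s_{1j}\Big),\qquad \bH=\frac2N\sum_{i<j}h_{ij}(1-s_{ij}).
\]
Then $Z$ is unitary, $\|L\|\le1$ and $\|J\|\le1$.

\begin{proposition}\label{prop:rel}
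On $\ell^2(\cX)$,
\begin{equation}\label{eq:cross}
LZ^{-1}=Z^{-1}L-2Z^{-1}\big(J-\tfrac1N\big),
\end{equation}
and
\begin{equation}\label{eq:dyn}
[\bH,Z]=ZL,\qquad[\bH,L]=0 .
\end{equation}
\end{proposition}

\begin{proof}
We have $[d_1,z_1]=\sum_{j>1}z_js_{1j}=\sum_{j>1}s_{1j}z_1$, which gives \eqref{eq:cross}. The identity $-h_{1j}(z_j-z_1)=z_1c_{1j}$ gives $[\bH,Z]=ZL$.

The function $\sum_{i<j}h_{ij}$ is constant on $\cX$, and $H'=\sum_{i<j}h_{ij}s_{ij}$ commutes with all permutations. Hence $[H',d_1]=\sum_j[H',c_{1j}]s_{1j}$, which equals
\[
\sum_{j}h_{1j}(c_{j1}-c_{1j})+\sum_{j\ne l}\Big(h_{1l}(c_{lj}-c_{1j})s_{1l}s_{1j}+h_{jl}(c_{1l}-c_{1j})s_{jl}s_{1j}\Big),
\]
with $j,l>1$. The first sum vanishes because its terms are odd under $z_j/z_1\mapsto z_1/z_j$. In the last term use $s_{jl}s_{1j}=s_{1j}s_{1l}$ and exchange $j$ with $l$. The coefficient of $s_{1l}s_{1j}$ becomes $h_{1l}(c_{lj}-c_{1j})+h_{jl}(c_{1j}-c_{1l})$. Its two summands are $\mp z_1z_jz_l/\big((z_j-z_1)(z_l-z_1)(z_j-z_l)\big)$, so it vanishes.
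\end{proof}

\subsection{The tagged spin}
The group $\Sy_N$ acts on $\ell^2(\cX)\otimes(\C^n)^{\otimes N}$ by permuting coordinates and tensor factors simultaneously. Let $\cK$ be the space of vectors fixed by the stabilizer of the index $1$. It is preserved by $Z,L,J,\bH$ and by the matrix units $S_{ab}$ of the first tensor factor. The $S_{ab}$ commute with $Z,L,J,\bH$.

Given $F\in\cK$ and $x\in\T_N$, evaluate $F$ at an ordering with $z_1=\zeta_x$, and place the $i$-th tensor factor at the site $z_i$. The result $F_x\in\cH_N$ does not depend on the ordering. Up to normalization, this identifies $\cK$ with $\bigoplus_{x\in\T_N}\cH_N$. The $\Sy_N$-invariant vectors form the image of the isometry
\[
\iota\colon\cH_N\to\cK,\qquad\iota\Psi=N^{-1/2}(\Psi,\dots,\Psi),
\]
and $\bH\iota=\iota H_N$. As block matrices, $Z=\operatorname{diag}(\zeta_x)$ and $S_{ab}=\operatorname{diag}(E^x_{ab})$, while
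\begin{equation}\label{eq:blocks}
L_{xy}=\frac2N\,\frac{\zeta_y}{\zeta_y-\zeta_x}P_{xy},\quad J_{xy}=\frac{P_{xy}}N\quad(x\ne y),\qquad L_{xx}=0,\quad J_{xx}=\frac1N .
\end{equation}

To an operator $X$ on $\cK$ we attach an $n\times n$ matrix $\ob X$ of observables of the chain:
\[
\ob X_{ab}:=\iota^*S_{ab}X\iota=\frac1N\sum_{x,y}E^x_{ab}X_{xy}.
\]
Its entries have norm at most $\|X\|$. For example, $\ob{Z^{-k}}_{ab}=\frac1N\sum_xe^{-ikx}E^x_{ab}$ is a Fourier coefficient of the magnetization.

\begin{lemma}\label{lem:fact}
If $X$ commutes with all $S_{ab}$, then $\ob{XJY}=\ob X\ob Y-\frac{n-1}N\ob{XY}$.
\end{lemma}

\begin{proof}
Comparing blocks gives $J=\sum_{c,d}S_{cd}\,\iota\iota^*S_{dc}-\frac{n-1}N$. Now use $S_{ab}XS_{cd}=\delta_{bc}S_{ad}X$.
\end{proof}

\section{Statement of the main theorem: the hydrodynamic limit}

Convergence of matrices of observables is meant entry by entry.

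\begin{definition}
A sequence of states $\omega_N$ \textbf{satisfies the LLN} if, for all $k,p\ge0$, the matrix $\ob{Z^{-k}L^p}$ converges under $\omega_N$ to a scalar matrix $a_{k,p}\in M_n(\C)$. The \textbf{generating function} of the sequence is then the formal series
\begin{equation}\label{eq:GF}
A(x;v)=1+2\sum_{k,p\ge0}a_{k,p}\,e^{ikx}v^{-p-1}.
\end{equation}
\end{definition}

\begin{definition}\label{def:sol}
A \textbf{solution} of \eqref{eq:A} on an interval containing $0$ is a series \eqref{eq:GF} with $C^1$ coefficients $a_{k,p}(t)$ that satisfies \eqref{eq:A} coefficientwise, that is,
\begin{equation}\label{eq:ODE}
\frac{d}{dt}a_{k,p}=-ik\,a_{k,p+1}+2i\sum_{r=1}^kr\,a_{r,0}\,a_{k-r,p}.
\end{equation}
We also require that for each $k$ and each compact time interval there is $M$ with $\|a_{k,p}(t)\|\le M^{p+1}$ for all $p$.
\end{definition}

\begin{lemma}\label{lem:uniq}
A solution is determined by its value at $t=0$.
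\end{lemma}

\begin{proof}
The $a_{0,p}$ are constant. Suppose that two solutions agree at the levels below $k$. Their difference $b_p$ at level $k$ satisfies $b_p'=-ikb_{p+1}+2ik\,b_0a_{0,p}$. Gronwall's lemma, applied to $\sup_pM^{-p}\|b_p(t)\|$ with $M$ large, gives $b_p=0$.
\end{proof}

\begin{theorem}[The main theorem]\label{thm:main}
\leavevmode
\begin{enumerate}
\item If the states $\omega_N$ satisfy the LLN, then so do $\omega_N^t$ for every $t\in\R$. Their generating functions form a solution of \eqref{eq:A}.
\item Product states with profile $\varrho_0$ satisfy the LLN. Their generating function is the expansion of the function $A_0$ defined by \eqref{eq:T0}--\eqref{eq:WH}.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:intro1} and~\ref{thm:intro2} follow. Indeed, the case $p=0$ gives the convergence for $\varphi=e^{-ikx}$, $k\ge0$. The entries of $\ob{Z^{-k}}$ commute with their adjoints up to $O(1/N)$, so the adjoints converge too. Uniform approximation then gives all continuous $\varphi$. The step functions with values $(\omega_N^t(E^x_{ab}))_{a,b}$ take values in the compact convex set $\cD$, so their weak limit $\varrho(t)$ is a profile. It is Hermitian, and is therefore determined by its Fourier coefficients $a_{k,0}(t)$, $k\ge0$.

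\section{Proof of the hydrodynamic limit}

\subsection{Cherednik operators in product states}
Part (2) of Theorem~\ref{thm:main} rests on three helper theorems. We write $R=(v-L)^{-1}$, and $C_p$ denotes constants that depend only on $p$ and $n$.

\begin{theorem}\label{thm:h1}
Let $\omega$ be the product state on $\cH_N$ with $\varrho^N_x=\varrho$ for all $x$. For $|v|>1$,
\[
1+2\,\omega\ob R=\prod_{j=1}^N\Big(1+\frac{\varrho}{Nv/2-\lambda_j}\Big).
\]
In particular, this matrix tends to $\exp(\ell(v)\varrho)$ as $N\to\infty$.
\end{theorem}

\begin{theorem}\label{thm:h2}
Let $\omega,\omega'$ be product states on $\cH_N$, with matrices $\varrho_x,\varrho'_x$. Let $O$ be an entry of $\ob{Z^{-k}L^p}$, where $k\in\Z$, $p\ge0$.
\begin{enumerate}
\item $\omega(O^*O)-|\omega(O)|^2\le C_p(\log N)^{2p}/N$.
\item If $0<\varepsilon\le1$ and $B=\{x:\|\varrho_x-\varrho_x'\|>\varepsilon\}$, then
\[
|\omega(O)-\omega'(O)|\le C_p\big(\varepsilon+(|B|/N)^{1/4}\big).
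\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:h3}
Let $\varrho_0$ be constant on each of finitely many arcs that partition $\T$, and let $\varrho_x^N=\varrho_0(x)$. Then $\omega_N\ob{Z^{-k}L^p}$ tends to the coefficient $a_{k,p}$ of $A_0$, for all $k,p\ge0$.
\end{theorem}

\subsection{Proof of the main Theorem~\ref{thm:main}}
The seminorm $\|O\|_\omega=\omega(O^*O)^{1/2}$ satisfies $\|OO'\|_\omega\le\|O\|\,\|O'\|_\omega$. Hence sums and products of uniformly bounded convergent observables converge to the sums and products of the limits.

\smallskip
\textbf{The LLN propagates.}
We claim that $\ob W$ converges under $\omega_N$ for every word $W$ in $Z^{-1}$ and $L$. Use induction on the length of $W$, and then on the number of pairs of letters in which $L$ stands to the left of $Z^{-1}$. If there is no such pair, the claim is the hypothesis. Otherwise $W=W_1LZ^{-1}W_2$. By \eqref{eq:cross} and Lemma~\ref{lem:fact},
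\[
\ob W=\ob{W_1Z^{-1}LW_2}-2\ob{W_1Z^{-1}}\ob{W_2}+O(1/N)
\]
in operator norm, and the induction hypothesis applies to the right side.

By \eqref{eq:dyn}, $(\bH+L)Z^{-1}=Z^{-1}\bH$ and $\bH$ commutes with $L$. Thus $e^{it\bH}Z^{-1}e^{-it\bH}=e^{-itL}Z^{-1}$, and
\begin{equation}\label{eq:exact}
e^{itH_N}\ob{Z^{-k}L^p}e^{-itH_N}=\big\langle(e^{-itL}Z^{-1})^kL^p\big\rangle .
\end{equation}
Since $\|L\|\le1$, the right side is a series of terms $\ob W$ that converges in norm, uniformly in $N$. So $\omega_N^t$ satisfies the LLN. The entries of the limits $a_{k,p}(t)$ are bounded by $1$.

\smallskip
\textbf{The limit equation.}
Iterating \eqref{eq:cross} gives, for fixed $m$,
\[
LZ^{-m}=Z^{-m}L-2\sum_{l=1}^mZ^{-l}JZ^{-(m-l)}+O(1/N).
\]
Therefore
\[
[\bH,Z^{-k}]=-\sum_{j=0}^{k-1}Z^{-j}LZ^{-(k-j)}=-kZ^{-k}L+2\sum_{r=1}^kr\,Z^{-r}JZ^{-(k-r)}+O(1/N).
\]
By Lemma~\ref{lem:fact},
\[
\frac d{dt}\,\omega_N^t\ob{Z^{-k}L^p}=-ik\,\omega_N^t\ob{Z^{-k}L^{p+1}}+2i\sum_{r=1}^kr\,\omega_N^t\big(\ob{Z^{-r}}\ob{Z^{-(k-r)}L^p}\big)+O(1/N).
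\]
Integrate in $t$ and let $N\to\infty$, using dominated convergence. This gives \eqref{eq:ODE} and proves part (1).

\smallskip
\textbf{Product states.}
By Theorem~\ref{thm:h2}(1), it is enough to find the limits of the expectations. Given $\varepsilon$, choose a profile $\varrho_0'$ as in Theorem~\ref{thm:h3} with $\|\varrho_0-\varrho_0'\|_{L^1}\le\varepsilon^2$. Apply Theorem~\ref{thm:h2}(2) to $\varrho_x^N$ and $\varrho_0'(x)$. By Markov's inequality, $\limsup|B|/N\le\varepsilon$. Hence every limit point of $\omega_N\ob{Z^{-k}L^p}$ lies within $C_p\varepsilon^{1/4}$ of the corresponding coefficient of the factor $A_0'$ of $\varrho_0'$.

As $\varepsilon\to0$, the functions $\exp(-\ell\varrho_0')$ tend to $T_0^{-1}$ boundedly and in measure. The corresponding multiplication operators converge strongly on $L^2$. The series after \eqref{eq:WH} then shows that $A_0'\to A_0$ in $L^2$, boundedly for large $|v|$. So the Laurent coefficients converge, which proves part (2).\qed

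\subsection{Hecke relations: Proof of Theorem~\ref{thm:h1}}
Both sides are covariant under $U(n)$, so we may take $\varrho=\operatorname{diag}(p_1,\dots,p_n)$. Both sides are then diagonal, and it suffices to compare the $(1,1)$ entries. Put $u=Nv/2$ and $R_i=(u-d_i)^{-1}$, so that $2R=NR_1$.

The state $\omega$ is a mixture, with multinomial weights, of the normalized traces on the subspaces with $N_a$ spins of colour $a$. Fix such a subspace. Put $k=N_1$ and $Y=\Sy_{N_1}\times\dots\times\Sy_{N_n}$, and let $e$ be the average over $Y$. Regard vectors of $\cH_N$ as $\Sy_N$-invariant vectors of $\ell^2(\cX)\otimes(\C^n)^{\otimes N}$. Taking the coefficient of $e_1^{\otimes N_1}\otimes\dots\otimes e_n^{\otimes N_n}$ identifies our subspace with $\ell^2(\cX)^Y$. The operator $N\ob{R_1}_{11}$ becomes $\sum_{i\le k}s_{1i}R_1s_{1i}$, where $s_{11}=1$. On $Y$-invariant functions this is $k\,eR_1e$.

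Let $\Phi_i=\prod_{j\le i}(1+R_j)$. The first relation in \eqref{eq:hecke} gives
\[
s_iR_{i+1}-R_is_i=-R_iR_{i+1}.
\]
Multiply on the left by $\Phi_{i-1}$, which commutes with $s_i$. For $i<k$ we have $es_i=s_ie=e$, so
\begin{equation}\label{eq:rec}
e\,\Phi_iR_{i+1}\,e=e\,\Phi_{i-1}R_i\,e .
\end{equation}
All these operators therefore equal $eR_1e$. Since $\Phi_k=1+\sum_{i\le k}\Phi_{i-1}R_i$, we obtain
\begin{equation}\label{eq:mono}
e\,\Phi_k\,e=e+k\,eR_1e .
\end{equation}
The operator $\Phi_k$ commutes with $Y$. It remains to find its normalized trace on $\ell^2(\cX)^Y$.

The ring $\cR^Y$ is a free module over the ring $\cS$ of symmetric polynomials, with a homogeneous basis of some degrees $\delta_m$. The space $\ell^2(\cX)^Y$ is its fibre at the roots of unity. The operator $\Phi_k$ is $\cS$-linear and preserves degree. So its diagonal entries $\phi_m$ in this basis are constants, and its trace on the fibre is $\sum_m\phi_m$. Its graded trace on $\cR^Y$ is $\sum_m\phi_mq^{\delta_m}$ times the Hilbert series of $\cS$. Thus the normalized trace on the fibre is the limit, as $q\uparrow1$, of the graded trace of $\Phi_k$ on $\cR^Y$ divided by that of the identity.

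Order the $Y$-orbit sums of monomials by their largest terms $z^\eta$. By Theorem~\ref{thm:cher}, $\Phi_k$ is triangular in this basis, with diagonal entries
\[
\prod_{i\le k}\Big(1+\frac1{u-\frac{N-1}2+k_i(\eta)}\Big).
\]
These entries are bounded. Orbits with a repeated exponent contribute $O((1-q)^{1-N})$ to either graded trace, so they are negligible. If the exponents are distinct, then $k_i(\eta)$ is the number of exponents larger than $\eta_i$. For a given set of $N$ distinct exponents, the orbits correspond to the colourings of this set with $N_a$ elements of colour $a$. Hence the normalized trace is the average of $\prod_{j\in I}\big(1+(u-\lambda_j)^{-1}\big)$ over the $k$-element subsets $I\subset\{1,\dots,N\}$.

After averaging with the multinomial weights, each $j$ belongs to $I$ independently with probability $p_1$. The result is $\prod_j\big(1+p_1/(u-\lambda_j)\big)$, as claimed. The limit follows from Riemann sums.\qed

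\subsection{Concentration and continuity: Proof of Theorem~\ref{thm:h2}}
By \eqref{eq:blocks},
\begin{equation}\label{eq:paths}
O=\frac1N\sum_{x_0,\dots,x_p}w(x_0,\dots,x_p)\,E^{x_0}_{ab}P_{x_0x_1}\cdots P_{x_{p-1}x_p},\qquad|w|=\prod_{i=1}^p\frac2{N|\zeta_{x_i}-\zeta_{x_{i-1}}|},
\end{equation}
where consecutive sites are distinct.

(1) If one $x_i$ is fixed, the sum of $|w|$ over the remaining sites is at most $(C\log N)^p$. Two paths without a common site are uncorrelated under $\omega$. The pairs of paths with a common site contribute at most $2(p+1)^2(C\log N)^{2p}/N$ to the variance.

(2) We first change the state on $B$ only. We use the discrete form of M.~Riesz's theorem: the matrices $\big(\frac1N\cot\frac{x-y}2\big)_{x\ne y}$ are bounded on $\ell^4(\T_N)$, uniformly in $N$; see \cite[Ch.~X, \S7]{Zyg}. The bound extends to functions with values in a Hilbert space \cite[\S5.5]{Gra}. Now
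\[
L=\sum_{c,d}S_{cd}\,\mathsf C\,S_{dc},\qquad\mathsf C_{xy}=\frac1N\Big(1+i\cot\frac{x-y}2\Big)\mathbf 1_{x\ne y}.
\]
So $L$ is uniformly bounded for the norm $\|F\|_4=(\sum_x\|F_x\|^4)^{1/4}$ on $\cK$.

Let $O'$ be the part of \eqref{eq:paths} coming from paths that avoid $B$. Its expectation does not depend on the $\varrho_x$ with $x\in B$. By telescoping, $O-O'$ is a sum of $p+1$ terms $\iota^*X_1\mathbf 1_BX_2\iota$. Here $\|X_1\|\le1$, and $X_2$ is a product of factors $L$ and $\mathbf 1_{B^c}$. For a unit vector $\Psi$ we have $\|\iota\Psi\|_4=N^{-1/4}$, so H\"older's inequality gives
\[
\|\mathbf 1_BX_2\iota\Psi\|\le|B|^{1/4}\|X_2\iota\Psi\|_4\le C_p(|B|/N)^{1/4}.
\]
Thus changing the state on $B$ changes $\omega(O)$ by at most $C_p(|B|/N)^{1/4}$.

We may now assume that $B$ is empty. Write $\varrho_x'-\varrho_x=n\varepsilon(\alpha_x-\beta_x)$ with $\alpha_x,\beta_x\in\cD$. By \eqref{eq:paths}, $\omega(O)$ is a polynomial of degree at most $p+1$ in the matrices $\varrho_x$. Let $G(s,s')$ be its value at the matrices $(1-s-s')\varrho_x+s\alpha_x+s'\beta_x$. On the triangle $s,s'\ge0$, $s+s'\le1$ these matrices define states, so $|G|\le1$ there. Hence the coefficients of $G$ are bounded by $C_p$, and
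\[
|\omega'(O)-\omega(O)|=|G(n\varepsilon,-n\varepsilon)-G(0,0)|\le C_p\varepsilon .\qed
\]

\subsection{Wiener--Hopf factorization: Proof of Theorem~\ref{thm:h3}}
\textbf{Splitting $L$.}
For a function $\kappa$ on $\T\setminus\{0\}$, let $K[\kappa]$ be the operator on $\cK$ with blocks $\frac1N\kappa(x-y)P_{xy}$ for $x\ne y$ and zero diagonal. It commutes with the $S_{ab}$. We have
\[
K[1]=J-\tfrac1N,\qquad K[e^{ilx}\kappa]=Z^lK[\kappa]Z^{-l},\qquad L=K[1+\kappa_0],\quad\kappa_0(x)=i\cot\tfrac x2 .
\]
The principal value Fourier coefficients of $\kappa_0$ are $\sgn(l)$.

Fix a smooth even function $\chi\colon\R\to[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. For $0<\delta\le1$ put $\chi_\delta(x)=\chi(x/\delta)$ and $L^\delta=K[\kappa_0\chi_\delta]$. The Fourier coefficients of $\chi_\delta$ are bounded in $\ell^1$, uniformly in $\delta$. So $\|L^\delta\|\le C$, for a constant $C\geq1$ independent of $N$ and $\delta$. The blocks of $[Z,L^\delta]$ have norm at most $2/N$ and vanish when $|x-y|>\delta$. Hence
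\begin{equation}\label{eq:comm}
\|[Z,L^\delta]\|\le\delta .
\end{equation}
The function $1+\kappa_0(1-\chi_\delta)$ is smooth. Its Fourier coefficients $\sigma_\delta(l)$ are summable for fixed $\delta$, and are bounded uniformly in $l$ and $\delta$. Also $\sigma_\delta(0)=1$, and as $\delta\to0$,
\[
\sigma_\delta(l)\to\sigma(l):=\begin{cases}1,&l\ge0,\\-1,&l<0.\end{cases}
\]
For fixed $\delta$ we obtain
\begin{equation}\label{eq:split}
L-L^\delta=\sum_{l\in\Z}\sigma_\delta(l)\,Z^lJZ^{-l}+O(1/N).
\end{equation}

\smallskip
\textbf{The resolvent identity.}
Fix $v$ with $|v|\ge10C$ and put $R^\delta=(v-L^\delta)^{-1}$. Let $\delta$ range over $1,\frac12,\frac13,\dots$. Pass to a subsequence of $N$ along which all the limits
\[
f_k=\lim\omega_N\ob{Z^{-k}R},\qquad r^\delta_{k,l}=\lim\omega_N\ob{Z^{-k}R^\delta Z^l}\qquad(k,l\in\Z)
\]
exist. By Theorem~\ref{thm:h2}(1), $\ob{Z^{-k}R}$ converges to $f_k$ under $\omega_N$. Insert \eqref{eq:split} into $R=R^\delta+R^\delta(L-L^\delta)R$ and apply Lemma~\ref{lem:fact}. This gives
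\begin{equation}\label{eq:res}
f_k=r^\delta_{k,0}+\sum_{l\in\Z}\sigma_\delta(l)\,r^\delta_{k,l}\,f_l .
\end{equation}
For every operator $X$ on $\cK$ and every state $\omega$, Parseval's identity and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:bessel}
\sum_{l\bmod N}|\omega(\iota^*Z^{-l}X\iota)|^2=\sum_x\big|\omega\big((X\iota)_x\big)\big|^2\le\|X\|^2 .
\end{equation}
Thus $(f_l)_l\in\ell^2$. Taking adjoints shows that $(r^\delta_{k,l})_l$ is bounded in $\ell^2$, uniformly in $\delta$.

\smallskip
\textbf{Homogeneous states.}
Suppose for a moment that the profile is a constant $\varrho$, and put $T=\exp(\ell(v)\varrho)$. By translation invariance, $f_l=0$ for $l\ne0$. By Theorem~\ref{thm:h1}, $1+2f_0=T$. Equation \eqref{eq:res} with $k=0$ reads $f_0=r^\delta_{0,0}(1+f_0)$. So for every $\delta$ and every subsequence,
\begin{equation}\label{eq:r}
r^\delta_{0,0}=r(\varrho):=(T-1)(T+1)^{-1}.
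\end{equation}
This holds for all $|v|\geq 10C$, with uniform bounds. Hence $\omega_N\ob{(L^\delta)^p}$ tends to the coefficient $r_p(\varrho)$ of $v^{-p-1}$ in $r(\varrho)$.

\smallskip
\textbf{Locality.}
Return to the step profile. We have
\[
\omega_N\ob{Z^{-k}(L^\delta)^p}_{ab}=\frac1N\sum_xe^{-ikx}g(x),\qquad g(x)=\sum_y\omega_N\Big(E^x_{ab}\big((L^\delta)^p\big)_{xy}\Big),
\]
and $\frac1N\sum_x|g(x)|^2\le C^{2p}$ by \eqref{eq:bessel}. The number $g(x)$ depends only on the state within distance $p\delta$ of $x$. If $\varrho_0$ has no jump within that distance, then $g(x)$ equals its value in the homogeneous state with matrix $\varrho_0(x)$. That value tends to $r_p(\varrho_0(x))_{ab}$.

The remaining sites form a fraction $O(p\delta)$ of $\T_N$ for large $N$. By the Cauchy--Schwarz inequality they contribute $O(C^p\sqrt{p\delta})$. Summing over $p$ and using \eqref{eq:comm} to move $Z^l$ to the left, we get
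\[
\lim_{\delta\to0}r^\delta_{k,l}=\int_\T e^{-i(k-l)x}\,r(\varrho_0(x))\,dx .
\]

\smallskip
\textbf{The factorization.}
The sequences $(\sigma_\delta(l)r^\delta_{k,l})_l$ are bounded in $\ell^2$ and converge termwise, so they converge weakly. We may therefore let $\delta\to0$ in \eqref{eq:res}. For $f=\sum_kf_ke^{ikx}\in L^2$ the result is
\[
f=r(\varrho_0)\big(1+(2\Pi-1)f\big).
\]
Multiplying on the left by $T_0+1$ and rearranging gives
\[
1+2\Pi f=T_0\big(1-2(1-\Pi)f\big).
\]
Hence $1+2\Pi f$ solves \eqref{eq:WH}. Since $\|1-T_0^{-1}\|_\infty<\frac12$, it equals $A_0$. The limit does not depend on the subsequence. So for $k\ge0$ the functions $\omega_N\ob{Z^{-k}R}$ converge boundedly on $|v|\ge10C$ to the $k$-th Fourier coefficient of $(A_0-1)/2$. Their Laurent coefficients converge as well.\qed

\section{Applications}

\subsection{Application 1: free streaming}
\begin{theorem}\label{thm:free}
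Let $\omega_N$ satisfy the LLN with a diagonal generating function $A(0)$, and write $\log A(0)=\sum_{k\ge0}F_k(v)e^{ikx}$. Then $A(t)$ is diagonal and
\begin{equation}\label{eq:stream}
\log A(t)=\sum_{k\ge0}\frac{e^{ikx}}{2\pi i}\oint\frac{e^{-ik\lambda t}F_k(\lambda)}{v-\lambda}\,d\lambda ,
\end{equation}
where the contour is a large circle that leaves $v$ outside. For product states whose profile takes commuting values, \eqref{eq:free} holds.
\end{theorem}

\begin{proof}
The $F_k$ are holomorphic outside a common disc and vanish at infinity. So \eqref{eq:stream} is correct at $t=0$. Define $A(t)$ by \eqref{eq:stream}. Then
\[
2\varrho_+=\sum_{k\ge0}\frac{e^{ikx}}{2\pi i}\oint e^{-ik\lambda t}F_k(\lambda)\,d\lambda,\qquad(\partial_t+v\partial_x)\log A=2\partial_x\varrho_+ .
\]
Thus $A$ is a solution, and Lemma~\ref{lem:uniq} applies.

A profile with commuting values is diagonal in a suitable basis. We then have $T_0^{-1}\exp(\ell\,\Pi\varrho_0)=\exp(-\ell\,(1-\Pi)\varrho_0)$ as series in $1/v$, with coefficients in every $L^q$, $q<\infty$. The image of the right side under $\Pi$ is $1$. Equation \eqref{eq:WH} determines these coefficients recursively, so $A_0=\exp(\ell\,\Pi\varrho_0)$ and $F_k=\hat\varrho_0(k)\,\ell$. Therefore $\hat\varrho(t,k)=\frac12\hat\varrho_0(k)\int_{-1}^1e^{-ik\lambda t}d\lambda$, which is \eqref{eq:free}.
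\end{proof}

\subsection{Application 2: half-wave maps}
We first justify the local equation \eqref{eq:T}.

\begin{proposition}\label{prop:local}
Let $T$ be holomorphic in $1/v$ near $v=\infty$, with values in $C^1([0,t_0];H^2(\T))$. Suppose that it solves \eqref{eq:T} with $T|_{t=0}=T_0$. Then its coefficient $\varrho$ has the same projection $\Pi\varrho$ as the profile of Theorem~\ref{thm:intro1}, for $0\le t\le t_0$.
\end{proposition}

\begin{proof}
Put $\partial=\partial_t+v\partial_x$, $\varrho_+=\Pi\varrho$ and $\varrho_-=\varrho-\varrho_+$. Since $2\partial_x\varrho_\pm=\partial_x\varrho\pm i|D|\varrho$, equation \eqref{eq:T} reads
\[
\partial T=2(\partial_x\varrho_+)T+2T\partial_x\varrho_- .
\]
For large $|v|$, solve $\Pi(T^{-1}A)=1$ by the Neumann series in the Banach algebra $C^1([0,t_0];H^2)$. Then $A=1+2\varrho_+/v+O(v^{-2})$. The function $Y=\partial A-2(\partial_x\varrho_+)A$ lies in $\Pi L^2$, and
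\[
T^{-1}Y=\partial(T^{-1}A)+2(\partial_x\varrho_-)\,T^{-1}A .
\]
The right side has only negative Fourier modes. So $\Pi(T^{-1}Y)=0$, which forces $Y=0$. Now apply Lemma~\ref{lem:uniq}.
\end{proof}

For a profile $Q$, define
\[
\mathcal E(Q)=\iint\frac{1-\tr Q(x)Q(y)}{|\zeta_x-\zeta_y|^2}\,dx\,dy .
\]
With the Hilbert--Schmidt norm, any $Q,Q'\in\cD$ satisfy
\[
2(1-\tr QQ')=\|Q-Q'\|^2+(1-\tr Q^2)+(1-\tr Q'^2).
\]
So $\mathcal E(Q)<\infty$ if and only if $Q\in H^{1/2}$ and $Q$ is a rank-one projection almost everywhere. In that case $\mathcal E(Q)=\frac12\sum_k|k|\,\|\hat Q(k)\|^2$.

\begin{theorem}\label{thm:HWM}
Suppose that $\mathcal E(\varrho_0)<\infty$. Then $\mathcal E(\varrho(t))\le\mathcal E(\varrho_0)$ for all $t\in\R$. For every smooth $\varphi$,
\begin{equation}\label{eq:weak}
\frac d{dt}\int\varphi\,\varrho\,dx=i\iint\frac{\varphi(x)-\varphi(y)}{|\zeta_x-\zeta_y|^2}\,[\varrho(t,x),\varrho(t,y)]\,dx\,dy
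\end{equation}
in the sense of distributions in $t$; this is the weak form of \eqref{eq:HWM}. If \eqref{eq:HWM} has a projection-valued solution $Q\in C^1([0,t_0];H^2)$ with $Q(0)=\varrho_0$, then $\varrho=Q$ on $[0,t_0]$.
\end{theorem}

\begin{proof}
The limit depends only on the profile, so we may choose the states. Take $\varrho^N_x=\varrho_0(x+s)$ with $s$ uniform in $[0,2\pi/N]$. For every $k\in\Z$,
\[
\sum_{x\in\T_N\setminus\{0\}}\frac{|1-\zeta_x^k|^2}{|1-\zeta_x|^2}\le N|k| .
\]
By Parseval's identity, the average over $s$ of $\omega_N(H_N)/N$ is therefore at most $\mathcal E(\varrho_0)$. The average $L^1$ distance from the step function to $\varrho_0$ tends to zero. By Markov's inequality we can choose $s=s_N$ so that the states have profile $\varrho_0$ and
\begin{equation}\label{eq:energy}
\limsup_N\frac1{N^2}\sum_{x\neq y}\frac{\omega_N^t(1-P_{xy})}{|\zeta_x-\zeta_y|^2}\le\mathcal E(\varrho_0).
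\end{equation}
This holds for all $t$, because the energy is conserved.

For a continuous function $\psi$ on $\T^2$, Theorem~\ref{thm:intro1} and uniform approximation give
\begin{equation}\label{eq:two}
\frac1{N^2}\sum_{x\ne y}\psi(x,y)\,\omega_N^t(E^x_{ab}E^y_{cd})\to\iint\psi(x,y)\,\varrho_{ab}(t,x)\varrho_{cd}(t,y)\,dx\,dy .
\end{equation}
The terms in \eqref{eq:energy} are nonnegative. Truncate the kernel, apply \eqref{eq:two}, and use monotone convergence. This gives $\mathcal E(\varrho(t))\le\mathcal E(\varrho_0)$.

Next, the Heisenberg equation reads
\[
\frac d{dt}\,\frac1N\sum_x\varphi(x)\,\omega_N^t(E^x_{ab})=\frac i{N^2}\sum_{x\ne y}\frac{\varphi(x)-\varphi(y)}{|\zeta_x-\zeta_y|^2}\,\omega_N^t\big((E^x_{ab}-E^y_{ab})P_{xy}\big).
\]
The operator $(E^x_{ab}-E^y_{ab})P_{xy}$ anticommutes with $P_{xy}$. So its expectation is at most $C\omega_N^t(1-P_{xy})^{1/2}$ in modulus. By \eqref{eq:energy} and the Cauchy--Schwarz inequality, the pairs with $|x-y|\le\delta$ contribute $O(\sqrt\delta)$, uniformly in $N$ and $t$. The same bound holds for the integral in \eqref{eq:weak}. Away from the diagonal, use $E^x_{ab}P_{xy}=\sum_dE^x_{ad}E^y_{db}$ and \eqref{eq:two}. Integrating in time, and letting $N\to\infty$ and then $\delta\to0$, proves \eqref{eq:weak}.

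Finally, for a projection $Q$ we have $T:=\exp(\ell Q)=1+2Q/(v-1)$ and $\{\partial_xQ,Q\}=\partial_xQ$. With this $T$, equation \eqref{eq:T} reduces to \eqref{eq:HWM}. So Proposition~\ref{prop:local} gives $\Pi\varrho=\Pi Q$, and hence $\varrho=Q$.
\end{proof}

\subsection{Application 3: damping of spin helices}
\begin{theorem}\label{thm:helix}
Let $n=2$, $0<m\le1$, $0<\vartheta<\pi$, and
\[
\varrho_0(x)=\frac12\begin{pmatrix}1+m\cos\vartheta&m\sin\vartheta\,e^{-ix}\\ m\sin\vartheta\,e^{ix}&1-m\cos\vartheta\end{pmatrix}.
\]
The diagonal of $\varrho(t,x)$ does not change with $t$, and $\varrho_{21}(t,x)=c(t)e^{ix}$. If $m=1$, then $c(t)=\frac12\sin\vartheta\,e^{it\cos\vartheta}$. If $m<1$, then
\[
c(t)=\frac{\sin\vartheta\sin\pi m}{\pi}\int_{-1}^1\frac{s\,e^{-i\lambda t}\,d\lambda}{\big|(1+\cos\vartheta)\,s\,e^{i\pi m}+1-\cos\vartheta\big|^2},\qquad s=\Big(\frac{1+\lambda}{1-\lambda}\Big)^m .
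\]
In particular, $c(t)\to0$ as $t\to\infty$ when $m<1$.
\end{theorem}

\begin{proof}
The first column of $T_0$ is $(\alpha,\beta e^{ix})$, where
\[
\alpha=e^{\ell/2}\big(\cosh\tfrac{m\ell}2+\cos\vartheta\sinh\tfrac{m\ell}2\big),\qquad\beta=e^{\ell/2}\sin\vartheta\sinh\tfrac{m\ell}2 .
\]
Also $\det T_0=e^\ell$. Gaussian elimination gives
\[
T_0=A_0\begin{pmatrix}1&\beta e^{-ix}/\alpha\\0&1\end{pmatrix},\qquad A_0=\begin{pmatrix}\alpha&0\\\beta e^{ix}&e^\ell/\alpha\end{pmatrix}.
\]
With $y=e^{m\ell}$ we have
\[
\frac\beta\alpha=\frac{\sin\vartheta\,(y-1)}{(1+\cos\vartheta)y+1-\cos\vartheta}=2\int\frac{\mu(d\lambda)}{v-\lambda}
\]
for a measure $\mu$ on $[-1,1]$. For $m=1$, this measure is $\frac12\sin\vartheta\,\delta_{-\cos\vartheta}$. For $m<1$ we have $|\arg y|\le\pi m$, so $\beta/\alpha$ is bounded and holomorphic off $[-1,1]$ and vanishes at infinity. The boundary value of $y$ from above is $se^{-i\pi m}$, and Stieltjes inversion gives the stated density.

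Now replace $\beta$ in $A_0$ by $\alpha g$, where $g(t,v)=2\int e^{-i\lambda t}(v-\lambda)^{-1}\mu(d\lambda)$. Equation \eqref{eq:A} reduces to $\partial_tg+ivg=2ic(t)$ with $c(t)=\int e^{-i\lambda t}\mu(d\lambda)$, and this identity holds. Lemma~\ref{lem:uniq} completes the proof.
\end{proof}

\section{Comparison with previous related results}

Identity \eqref{eq:rec} is an error-free operator form of the recursion
\[
\Xi_i\approx\frac{\Xi_{i-1}}{1+\theta z\,\Xi_{i-1}}
\]
of Cuenca and Do{\l}\k{e}ga~\cite{CD}. Products like \eqref{eq:mono} also appear in the construction of the Yangian monodromy in~\cite{BGHP}. In~\cite{CD} the recursion turns the generating function of the first Cherednik operator into the moments of all the particles. Here it is used in the opposite direction: the joint spectrum of the $d_i$ is known, and the recursion yields the spectral data of $d_1$.

The link with kinetic theory is visible in \eqref{eq:T}. Suppose that $T=\exp\int B(x,\lambda,t)(v-\lambda)^{-1}d\lambda$ with $B$ diagonal. Then \eqref{eq:T} is the collisionless equation $\partial_tB+\lambda\,\partial_xB=0$, of the kind proposed in~\cite{BKMC,Bul}. Theorem~\ref{thm:free} is its rigorous form. When the axis of magnetization varies, the term $i[\,|D|\varrho,T]$ is of the same order as the transport term. So no purely local conservation law describes the Euler scale in general.

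We end with two things that are not proved here. We treat the transport of spin but not that of energy; Theorem~\ref{thm:main}(1) shows that the spin observables obey a closed system by themselves. We also verify the LLN at time zero only for product states. For local Gibbs states at finite temperature, Theorem~\ref{thm:main}(1) reduces the hydrodynamic limit of the magnetization to that static question, which we leave open.

\end{document}
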